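\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\fM}{\mathfrak{M}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\sgn}{\operatorname{sgn}}
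\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\renewcommand{\ss}{\mathrm{ss}}

\begin{document}
\title[Half-vertex operators and the Lefschetz property]{Half-vertex operators on quantum tori\\ and the Lefschetz property of wall-crossing}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The transfer matrices of the six-vertex model at the free fermion point are half-vertex operators which generate Hecke characters. When their spectral parameters are monomials in a quantum torus they cease to commute, and reordering them is the wall-crossing problem for quantum scattering diagrams. We show that the virtual characters produced in this way are genuine characters, and that their grading comes from an action of $\SL_2$. This proves the Lefschetz conjecture of Davison and Mandel. In particular, for every skew-symmetric quantum cluster algebra, each Laurent coefficient of each quantum theta function is a sum of quantum integers. The main ingredient is a formula which expresses wall-crossing in dimension two as a polynomial functor, with coefficients in the intersection cohomology of projective toric varieties.
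\end{abstract}

\maketitle

\section{Introduction}\noindent
Virtual characters that come from exactly solvable lattice models tend to be more positive than their definition suggests. Korff \cite{Ko} identified the transfer matrix of the asymmetric six-vertex model at its free fermion point with the half-vertex operator
\begin{equation}\label{A}
A(x;\tau)=\exp\Bigl(\sum_{k>0}\frac{\tau^k-1}{k}\,p_k[Y]\,x^k\Bigr)=\prod_{a}\frac{1-xy_a}{1-\tau xy_a}\,,
\end{equation}
whose matrix elements are characters of the Hecke algebras $\cH_m(\tau)$. On a cylinder the same model produces virtual characters, and their coproduct coefficients are Gromov--Witten invariants.

Hecke characters also display a finer kind of positivity, which reflects the hard Lefschetz theorem. Haiman \cite{Ha} proved that the irreducible characters take nonnegative, symmetric and unimodal values on the Kazhdan--Lusztig basis, and he conjectured the same for the virtual monomial characters. His conjecture is known for hook shapes \cite{Mc1,Hook} and for $m\le 10$ \cite{Mc2}. It is open in general, and we do not settle it here. We prove instead a general theorem of the same type for the virtual characters which arise when the spectral parameters in \eqref{A} no longer commute.

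Let $N=\Z^r$ carry an integral skew-symmetric form $\omega$, and consider the quantum torus with relations $z^\beta z^{\beta'}=t^{\omega(\beta,\beta')}z^{\beta+\beta'}$. To a graded character $P$ one attaches a quantum dilogarithm $\E(P;z^\beta)$, which is a half-infinite product of half-vertex operators. We call $P$ its \emph{exponent}. A product of such operators can be rewritten in another order at the cost of new factors, and a \emph{consistent scattering diagram} records all of these factors. It assigns an exponent $\Omega_\gamma(\theta)$ to each $\gamma\in\N^r\setminus\{0\}$ and each generic linear form $\theta$ with $\theta(\gamma)=0$. The diagram is determined by its \emph{incoming} exponents $\Omega^*_\gamma$, which can be prescribed freely. The remaining exponents are obtained from these by alternating sums. Precise definitions are given in Section \ref{sec:diagrams}.

Fix a connected complex reductive group $H$, which may be trivial. A \emph{Lefschetz character} is the character of a finite-dimensional $H\times\SL_2$-module, with $t$ as the coordinate on the torus of $\SL_2$. Equivalently, it is a sum of terms $\chi\cdot[n]_t$, where $\chi$ is an irreducible character of $H$ and $[n]_t=t^{n-1}+t^{n-3}+\dots+t^{1-n}$. Our main result is the following.

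\begin{theorem}\label{thm:main}
Consider a consistent scattering diagram, for an arbitrary form $\omega$, whose incoming exponents $\Omega^*_\gamma$ are Lefschetz characters.
\begin{enumerate}
\item[(i)] For every $\gamma$ and every generic $\theta\in\gamma^\perp$ the difference $\Omega_\gamma(\theta)-\Omega_\gamma^*$ is a Lefschetz character. Hence so is $\Omega_\gamma(\theta)$.
\item[(ii)] Every coefficient of every quantum theta function of the diagram is a Lefschetz character.
\end{enumerate}
\end{theorem}

For trivial $H$ this is the Lefschetz conjecture of Davison and Mandel \cite{DMa}. They showed that nonnegativity of the exponents is preserved by scattering, which quantises the positivity theorem of Gross, Hacking, Keel and Kontsevich \cite{GHKK}, and they obtained the Lefschetz property for acyclic seeds. For quantum cluster monomials, which form a part of the theta basis, the Lefschetz property is due to Davison \cite{Da}. In physics the corresponding statement is the strong positivity of protected spin characters, conjectured by Gaiotto, Moore and Neitzke \cite{GMN}. To the best of our knowledge, the case of general theta functions for arbitrary seeds and the refinement by $H$ are new.

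\subsection{Wall-crossing as a polynomial functor}
Scattering in any dimension is assembled from scattering in dimension two. However, the two-dimensional problems that occur have exponents which depend on $t$, even if the original exponents are all equal to $1$. For example, the Kronecker quiver produces the exponent $t+t^{-1}$. To prove nonnegativity one may split such an exponent into monomials and treat each as a separate wall. This step destroys the $\SL_2$-symmetry. We retain the symmetry by keeping track of the symmetric groups which permute equal factors.

\begin{proposition}\label{prop:two}
Let $\Pi\subset N_\R$ be a plane on which $\omega$ is nonzero. Let $\gamma_1,\dots,\gamma_s$ be nonzero vectors in $\Pi\cap\N^r$ with $\omega(\gamma_i,\gamma_j)\le0$ for $i<j$, and let $V_1,\dots,V_s$ be finite-dimensional graded $H$-modules. Then
\begin{equation}\label{reorder}
\E(\ch V_1;z^{\gamma_1})\cdots\E(\ch V_s;z^{\gamma_s})=\prod_{\beta}\E(\ch W_\beta;z^\beta)\,.
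\end{equation}
Here $\beta$ runs over the nonzero vectors of $\Pi\cap\N^r$, ordered so that $\omega(\beta,\beta')\ge0$ if $\beta$ precedes $\beta'$, and
\begin{equation}\label{W}
W_\beta=\bigoplus_{d_1\gamma_1+\dots+d_s\gamma_s=\beta}\Bigl(\cI_d\otimes\sgn\otimes V_1^{\otimes d_1}\otimes\dots\otimes V_s^{\otimes d_s}\Bigr)_{S_d}\,.
\end{equation}
The group $S_d=S_{d_1}\times\dots\times S_{d_s}$ permutes the tensor factors with Koszul signs. The graded $S_d$-module $\cI_d$ does not depend on the $V_i$. It is either zero or the intersection cohomology, centred in degree $0$, of a projective toric variety on which $S_d$ acts.
\end{proposition}

The idea of replacing a quiver by one whose dimension vector has all entries equal to $1$ goes back to Manschot, Pioline and Sen \cite{MPS}; see also \cite{RSW}. Our geometric input is the theorem of Meinhardt and Reineke \cite{MR} which identifies Donaldson--Thomas invariants with intersection cohomology, in the form given by Davison and Meinhardt \cite{DMe}. We recover the action of $S_d$ from it as a monodromy action, by adding a loop at each vertex. The passage to higher dimensions follows the attractor flow, as in \cite{KS,AB}.

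\subsection{Hecke characters and cluster algebras}
Let $\varepsilon_1,\dots,\varepsilon_r$ be the standard basis of $N$, and let $Y_1,\dots,Y_r$ be independent alphabets. Take as the incoming exponent of $\varepsilon_i$ the sum of the letters of $Y_i$, and set all other incoming exponents to zero. The exponents $\Omega_\gamma(\theta)$ are then symmetric functions. Under the quantum characteristic map $\chi_\tau^\lambda\mapsto s_\lambda$ of \cite{WW,Ko} they correspond to virtual Hecke characters.

\begin{corollary}\label{cor:schur}
For these incoming exponents and $\gamma=(m_1,\dots,m_r)$ one has
\[
\Omega_\gamma(\theta)=\sum_{\lambda^{1}\vdash m_1,\dots,\lambda^r\vdash m_r}c_{\lambda^1\dots\lambda^r}(t)\,s_{\lambda^1}[Y_1]\cdots s_{\lambda^r}[Y_r]\,,
\]
where each $c_{\lambda^1\dots\lambda^r}(t)$ is a sum of quantum integers. Thus $\Omega_\gamma(\theta)$ corresponds to a genuine graded character of $\cH_{m_1}(\tau)\otimes\dots\otimes\cH_{m_r}(\tau)$ with a commuting action of $\SL_2$. The same holds for the coefficients of the theta functions.
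\end{corollary}

At $t=1$ these are the scattering diagrams of generalised cluster algebras, whose positivity was proved by Burcroff, Lee and Mou \cite{BLM}. Alphabets with the single letter $1$ give ordinary quantum cluster algebras.

\begin{corollary}\label{cor:cluster}
In a skew-symmetric quantum cluster algebra, every coefficient of the expansion of a quantum theta function in any quantum cluster is a sum of quantum integers. In particular, its even and odd parts in $t$ are symmetric and unimodal.
\end{corollary}

\subsection{Outline of the article}
Section \ref{sec:prelim} fixes conventions for graded modules and half-vertex operators, and computes the action of these operators on a monomial.

Section \ref{sec:two} studies thin representations of an acyclic quiver and proves Proposition \ref{prop:two}.

Section \ref{sec:diagrams} describes scattering diagrams through factorisations in the quantum torus and determines their local structure.

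Section \ref{sec:main} proves Theorem \ref{thm:main} and its corollaries.

\medskip
\noindent{\bf Notation.} We write $\N=\Z_{\ge0}$ and $N^+=\N^r\setminus\{0\}$. The sum of the entries of an integer vector $\beta$ is $|\beta|$, and $\le$ is the componentwise order. Cohomology has complex coefficients.

\section{Combinatorial preliminaries}\label{sec:prelim}

\subsection{Graded modules}
Let $R$ be the character ring of $H$. A graded module $V=\bigoplus_kV^k$ is always bounded below and finite-dimensional in each degree. Its character is $\ch V=\sum_kt^k\ch V^k\in R((t))$. We write $t^jV$ for $V$ with all degrees raised by $j$.

We regard $V$ as a super vector space in which $V^k$ has parity $k$. Permutations of tensor factors and the symmetric algebra $\Sym V$ are formed with Koszul signs. In particular,
\begin{equation}\label{shift}
(tV)^{\otimes m}\cong t^m\,\sgn\otimes V^{\otimes m}
\end{equation}
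as graded $S_m$-modules. A module over $\SL_2$ is graded by its weights.

\begin{lemma}\label{lem:closure}
Sums and products of Lefschetz characters are Lefschetz characters. If $V_1,\dots,V_s$ are finite-dimensional $H\times\SL_2$-modules and $C$ is a finite-dimensional $S_d\times\SL_2$-module, then $(C\otimes\bigotimes_iV_i^{\otimes d_i})_{S_d}$ has a Lefschetz character.
\end{lemma}

\begin{proof}
The first assertion is clear. The parity decomposition of $V_i$ is the eigenspace decomposition of the central element $-1\in\SL_2$, so $H\times\SL_2$ acts by even operators. Its diagonal action therefore commutes with the Koszul action of $S_d$ and descends to the coinvariants.
\end{proof}

\subsection{Half-vertex operators}
Expand $P\in R((t))$ in the weights $e^w$ of a maximal torus of $H$ as $P=\sum_{w,k}n_{w,k}\,e^wt^k$, and set
\begin{equation}\label{E}
\E(P;z)=\prod_{j\ge0}\prod_w\;\frac{\prod_{k\text{ even}}\,(1+e^wt^{k+2j+1}z)^{n_{w,k}}}{\prod_{k\text{ odd}}\,(1-e^wt^{k+2j+1}z)^{n_{w,k}}}\,.
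\end{equation}
This is a power series in $z$ with coefficients in $R((t))$, and
\begin{equation}\label{linear}
\E(P+P';z)=\E(P;z)\,\E(P';z)\,,\qquad \E(P;z)=1+\frac{tP}{1-t^2}\,z+O(z^2)\,.
\end{equation}
If $P=\ch V$ and $u$ is a variable of degree $2$, then
\begin{equation}\label{ESym}
\E(\ch V;z)=\sum_{m\ge0}z^m\ch\Sym^m\bigl(tV\otimes\C[u]\bigr)\,.
\end{equation}

\begin{remark}
For $P=y_1+y_2+\cdots$ one has $\E(P;t^{-1}z)/\E(P;tz)=\prod_a(1+y_az)$. The plethystic substitution $Y\mapsto(\tau-1)Y$ turns this product into the six-vertex operator $A(-z;\tau)^{-1}$ from \eqref{A}.
\end{remark}

Let $\T$ be the algebra of formal sums $\sum_{\beta\in\N^r}c_\beta z^\beta$ with $c_\beta\in R((t))$ and product $z^\beta z^{\beta'}=t^{\omega(\beta,\beta')}z^{\beta+\beta'}$. Since $t/(1-t^2)$ is a unit, \eqref{linear} and induction on $|\beta|$ give the following.

\begin{lemma}\label{lem:unique}
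Let $\Gamma\subset N^+$ be closed under addition, and fix a total order on $\Gamma$. Every $g\in\T$ such that $g-1$ is supported on $\Gamma$ is an ordered product $\prod_{\beta\in\Gamma}\E(P_\beta;z^\beta)$ for unique $P_\beta\in R((t))$.
\end{lemma}

The next lemma will govern the bending of broken lines. In it $m$ may belong to any lattice containing $N$ to which $\omega$ has been extended.

\begin{lemma}\label{lem:bend}
Let $P$ be a Lefschetz character, and suppose that $n=\omega(\beta,m)$ is nonzero. Put $\epsilon=-n/|n|$. Then
\[
\E(P;z^\beta)^{\epsilon}\,z^m\,\E(P;z^\beta)^{-\epsilon}=\sum_{k\ge0}c_k\,z^{m+k\beta}\,,
\]
where every $c_k$ is a Lefschetz character.
\end{lemma}

\begin{proof}
As $z^\beta z^m=t^{2n}z^mz^\beta$, the left hand side equals
\[
z^m\,\bigl(\E(P;t^{2n}z^\beta)/\E(P;z^\beta)\bigr)^\epsilon.
\]
In this quotient the product over $j$ in \eqref{E} telescopes. For either sign of $n$ there remain $|n|$ values of $j$, and the powers $t^{2j+1}$ for these values are the terms of $t^n\,[|n|]_t$.

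Write $P=\ch V$, where $V=V_{\rm ev}\oplus V_{\rm odd}$ is an $H\times\SL_2$-module, and let $D$ be the irreducible $\SL_2$-module of dimension $|n|$. The quotient is then $\sum_kc_k(t^nz^\beta)^k$ with
\[
c_k=\sum_{a+b=k}\ch\Lambda^a(V_{\rm ev}\otimes D)\,\ch S^b(V_{\rm odd}\otimes D)\,.
\]
Here $\Lambda^a$ and $S^b$ are the ordinary exterior and symmetric powers, so $c_k$ is a Lefschetz character. Finally, $z^m(t^nz^\beta)^k=z^{m+k\beta}$.
\end{proof}

\subsection{Symmetric sequences}
A \emph{symmetric sequence} is a family $F=(F_d)_{d\in\N^s}$ of graded $S_d$-modules. The induction product
\[
(F*F')_d=\bigoplus_{d'+d''=d}\Ind_{S_{d'}\times S_{d''}}^{S_d}F_{d'}\otimes F'_{d''}
\]
is symmetric monoidal, again with Koszul signs. Hence $\Sym F$ is defined when $F_0=0$. Given finite-dimensional graded $H$-modules $U_1,\dots,U_s$, put
\[
F_d\langle U\rangle=\Bigl(F_d\otimes U_1^{\otimes d_1}\otimes\dots\otimes U_s^{\otimes d_s}\Bigr)_{S_d}\,.
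\]
This is the usual passage from representations of symmetric groups to polynomial functors \cite[Ch.~I, App.~A]{Mac}. It is additive and symmetric monoidal. It therefore sends induction products to tensor products and commutes with $\Sym$.

\section{Wall-crossing in dimension two}\label{sec:two}
Throughout this section $\Pi$ and $\gamma_1,\dots,\gamma_s$ are as in Proposition \ref{prop:two}. For $d\in\N^s$ we write $\gamma(d)=\sum_id_i\gamma_i$.

\subsection{Thin representations}
Let $Q$ be the acyclic quiver on the vertices $1,\dots,s$ with $\omega(\gamma_j,\gamma_i)$ arrows from $j$ to $i$ for all $i<j$. The linear form $\beta\mapsto|\beta|$ is nonzero on $\Pi$. Hence there is a linear form $\xi$ on $\Pi$, rational on the $\gamma_i$, such that
\[
\omega(\beta,\beta')=\xi(\beta)\,|\beta'|-\xi(\beta')\,|\beta|\qquad(\beta,\beta'\in\Pi)\,.
\]
Define the slope of $d\ne0$ by $\mu(d)=\xi(\gamma(d))/|\gamma(d)|$. Then
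\begin{equation}\label{slope}
\mu(d)-\mu(d')\quad\text{has the same sign as}\quad\omega(\gamma(d),\gamma(d'))\,.
\end{equation}

Let $Q_d$ be the quiver obtained from $Q$ by replacing the vertex $i$ with $d_i$ copies. Each copy of $j$ is joined to each copy of $i$ by a full set of the arrows from $j$ to $i$. The total number of arrows is
\[
a(d)=\sum_{i<j}d_id_j\,\omega(\gamma_j,\gamma_i)\,.
\]
A representation of $Q_d$ is \emph{thin} if it has dimension $1$ at every vertex. Thin representations form a vector space $E_d=\C^{a(d)}$, on which the torus $T_d=(\C^*)^{|d|}$ acts by changes of basis. The group $S_d$ acts compatibly on both, by permuting the copies.

A subrepresentation of a thin representation is a set of vertices. Counting its copies of each $i$ gives a vector in $\N^s$, and hence a slope. Let $E_d^{\ss}\subset E_d$ be the semistable locus, where no nonzero subrepresentation has slope greater than $\mu(d)$. Since $Q_d$ is acyclic, the quotient $M_d=E_d^{\ss}/\!\!/T_d$ is a projective toric variety if it is nonempty \cite{King}.

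\begin{definition}
If $E_d^{\ss}$ contains a stable point, let $\cI_d=t^{-\dim M_d}IH^*(M_d)$, with its natural action of $S_d$. Otherwise let $\cI_d=0$.
\end{definition}

\begin{lemma}\label{lem:HL}
The grading of $\cI_d$ is the weight grading for an action of $\SL_2$ which commutes with $S_d$.
\end{lemma}

\begin{proof}
The sum of the $S_d$-translates of an ample class on $M_d$ is ample and invariant. By the hard Lefschetz theorem for intersection cohomology \cite{BBD}, multiplication by this class and the grading operator extend to an $\mathfrak{sl}_2$-triple. The third member of the triple is determined by the other two, so it commutes with $S_d$ as well.
\end{proof}

We shall compare the graded $S_d$-modules
\[
\cA_d=t^{-a(d)}H^*_{T_d}(E_d)\,,\qquad\cA_d^{\ss}=t^{-a(d)}H^*_{T_d}(E_d^{\ss})\,.
\]
For a slope $\mu$, let $\cA^\mu$ be the symmetric sequence with terms $\C$ for $d=0$, $\cA_d^{\ss}$ for $d$ of slope $\mu$, and zero otherwise.

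\subsection{The Harder--Narasimhan recursion}
The following is the equivariant form of a familiar identity \cite{Re}.

\begin{lemma}\label{lem:HN}
There is an isomorphism of graded $S_d$-modules
\[
\cA_d\cong\bigoplus_{(d^1,\dots,d^p)}t^{\sum_{k<l}\omega(\gamma(d^k),\gamma(d^l))}\;\Ind_{S_{d^1}\times\dots\times S_{d^p}}^{S_d}\cA^{\ss}_{d^1}\otimes\dots\otimes\cA^{\ss}_{d^p}\,,
\]
where the sum runs over the decompositions $d=d^1+\dots+d^p$ into nonzero vectors with $\mu(d^1)>\dots>\mu(d^p)$.
\end{lemma}

\begin{proof}
The Harder--Narasimhan filtration of a thin representation is an ordered partition $(B_1,\dots,B_p)$ of the vertices of $Q_d$. Let $d^k$ count the vertices in $B_k$, and let $a_{kl}$ be the number of arrows from $B_k$ to $B_l$. The corresponding stratum is defined by two conditions: the restriction to each $B_k$ is semistable, and all arrows from $B_k$ to $B_l$ with $k<l$ vanish. The stratum is therefore a $T_d$-equivariant vector bundle over $\prod_kE^{\ss}_{d^k}$, and it has codimension $c=\sum_{k<l}a_{kl}$ in $E_d$.

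The group $S_d$ permutes the partitions of a fixed type $(d^1,\dots,d^p)$ transitively, with stabiliser $S_{d^1}\times\dots\times S_{d^p}$. The union of the strata of one type is thus smooth and $S_d$-stable, and its equivariant cohomology is the induced module of $\bigotimes_kH^*_{T_{d^k}}(E^{\ss}_{d^k})$.

The stratification is equivariantly perfect \cite{Ki}, so its Gysin sequences break into short exact sequences. These are $S_d$-equivariant, because algebraic automorphisms preserve Thom classes. Hence $H^*_{T_d}(E_d)$ is the direct sum of the induced modules, each shifted by $t^{2c}$.

It remains to compare the normalisations. We have $a(d)=\sum_ka(d^k)+\sum_{k<l}(a_{kl}+a_{lk})$, and so
\[
2c-a(d)+\sum_ka(d^k)=\sum_{k<l}(a_{kl}-a_{lk})=\sum_{k<l}\omega(\gamma(d^k),\gamma(d^l))\,.\qedhere
\]
\end{proof}

\subsection{Integrality with symmetric group actions}
We recall the integrality theorem. Let $\widehat Q$ be any finite quiver with a slope function. Fix a slope $\mu$, and assume that the antisymmetrised Euler form vanishes on every pair of dimension vectors of slope $\mu$. For $d$ of slope $\mu$, or $d=0$, let $p:\fM_d\to\cM_d$ be the map from the stack of semistable representations to its coarse moduli space. Let $\cB_d$ be the perverse intersection complex of $\cM_d$ if a stable representation of dimension $d$ exists, and zero otherwise.

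The direct sum of representations defines finite maps $\oplus:\cM_{d'}\times\cM_{d''}\to\cM_{d'+d''}$. The rule $(F,F')\mapsto\oplus_*(F\boxtimes F')$ is a symmetric monoidal product of complexes on $\bigsqcup_d\cM_d$. The symmetric algebra below is taken for this product, with Koszul signs.

\begin{theorem}[Meinhardt--Reineke, Davison--Meinhardt]\label{thm:int}
There is an isomorphism of complexes of sheaves
\[
\bigoplus_dRp_*\C_{\fM_d}[\dim\fM_d]\;\cong\;\Sym\Bigl(\bigoplus_{d\ne0}\cB_d\otimes H^*(B\C^*)[-1]\Bigr)\,.
\]
\end{theorem}

This is \cite[Theorem A]{DMe} for the zero potential, combined with the decomposition theorem for $p$, which identifies $Rp_*\C$ with the sum of its shifted perverse cohomology sheaves; see also \cite{MR}. The extra sign which is used in \cite{DMe} to twist the symmetry is trivial on pairs of equal dimension vectors, so it does not change the isomorphism class of the right hand side.

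\begin{lemma}\label{lem:sym}
For every slope $\mu$ there is an isomorphism of symmetric sequences
\[
\cA^\mu\cong\Sym\Bigl(\bigoplus_{\mu(d)=\mu}t^{1-|d|}\,\cI_d\otimes\C[u]\Bigr)\,.
\]
\end{lemma}

\begin{proof}
Let $\widehat Q$ be $Q$ with one loop added at each vertex, and keep the slope function. The loops do not affect the antisymmetrised Euler form, which is $\pm\omega(\gamma(d),\gamma(d'))$. By \eqref{slope}, Theorem \ref{thm:int} applies. The loops have the same total dimension as the group of changes of basis, so $\dim\fM_d=a(d)$.

Let $X_d=\prod_i\C^{d_i}/S_{d_i}$. The eigenvalues of the loops define a map $c:\cM_d\to X_d$. It is projective, since the only oriented cycles in $\widehat Q$ are powers of the loops. It intertwines $\oplus$ with the union of multisets $X_{d'}\times X_{d''}\to X_{d'+d''}$. By the K\"unneth formula, $Rc_*$ is symmetric monoidal and commutes with $\Sym$.

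Let $X_d^\circ\subset X_d$ be the open set on which each loop has distinct eigenvalues. Let $C_d\to X_d^\circ$ be the Galois cover, with group $S_d$, which orders the eigenvalues at each vertex. Over $C_d$ the space at the vertex $i$ splits into $d_i$ labelled eigenlines, and every subrepresentation is a sum of eigenlines. A representation of $\widehat Q$ with ordered eigenvalues is therefore the same as a point of $C_d$ together with a thin representation of $Q_d$. This correspondence preserves semistability and stability. We obtain isomorphisms
\[
\fM_d\times_{X_d}C_d\cong[E_d^{\ss}/T_d]\times C_d\,,\qquad\cM_d\times_{X_d}C_d\cong M_d\times C_d\,,
\]
which are equivariant for the diagonal action of $S_d$ on the right hand sides. Moreover, $\widehat Q$ has a stable representation of dimension $d$ if and only if $E_d^{\ss}$ has a stable point. Indeed, stability and distinctness of the eigenvalues are open conditions on an irreducible variety, and the second is nonempty.

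Consequently, on $X_d^\circ$ the cohomology sheaves of $Rc_*Rp_*\C[\dim\fM_d]$ form the graded local system attached to the $S_d$-module $\cA_d^{\ss}$. Those of $Rc_*\cB_d$ form the graded local system attached to $t^{-|d|}\cI_d$, the shift being the dimension of $C_d$.

Finally, over $X_d^\circ$ the union map from $X_{d'}\times X_{d''}$ is the covering
\[
C_d/(S_{d'}\times S_{d''})\longrightarrow C_d/S_d\,.
\]
Hence on these local systems the monoidal product is the induction product, with the same symmetry. Apply $Rc_*$ to Theorem \ref{thm:int}, restrict to $X_d^\circ$, and take cohomology sheaves. As $H^*(B\C^*)[-1]=t\,\C[u]$, the lemma follows.
\end{proof}

\subsection{The reordering formula}

\begin{proof}[Proof of Proposition \ref{prop:two}]
Put $U_i=tV_i$. To a symmetric sequence $F$ attach the series
\[
F(z)=\sum_d\ch F_d\langle U\rangle\,z^{\gamma(d)}\in\T\,.
\]
We compute $\cA(z)$ in two ways.

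First, $H^*_{T_d}(E_d)=\C[u]^{\otimes|d|}$, with $S_d$ permuting the factors. Hence
\[
\cA_d\langle U\rangle=t^{-a(d)}\bigotimes_i\Sym^{d_i}(tV_i\otimes\C[u])\,.
\]
Since $z^{d_1\gamma_1}\cdots z^{d_s\gamma_s}=t^{-a(d)}z^{\gamma(d)}$, equation \eqref{ESym} shows that $\cA(z)$ is the left hand side of \eqref{reorder}.

Second, Lemma \ref{lem:HN} gives $\cA(z)=\prod_\mu\cA^\mu(z)$, with the slopes in decreasing order. By \eqref{slope} this is the order on the right hand side of \eqref{reorder}. Lemma \ref{lem:sym} and \eqref{ESym} give
\[
\cA^\mu(z)=\prod_{\mu(d)=\mu}\E\bigl(\ch t^{-|d|}\cI_d\langle U\rangle;\,z^{\gamma(d)}\bigr)\,,
\]
where the factors commute. By \eqref{shift}, the module $t^{-|d|}\cI_d\langle U\rangle$ is the summand of \eqref{W} indexed by $d$. Collecting the factors with $\gamma(d)=\beta$ by means of \eqref{linear} completes the proof.
\end{proof}

\begin{corollary}\label{cor:two}
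If the $\ch V_i$ in Proposition \ref{prop:two} are Lefschetz characters, then every summand in \eqref{W} has a Lefschetz character. The summand indexed by the $i$th unit vector is $V_i$.
\end{corollary}

\begin{proof}
The first assertion follows from Lemmas \ref{lem:HL} and \ref{lem:closure}. For a unit vector $d$, the variety $M_d$ is a point.
\end{proof}

\begin{example}
Let $s=2$ and $\omega(\gamma_2,\gamma_1)=1$. For $d=(k,1)$ the quiver $Q_d$ is a star and $M_d$ is a point. Take $V_2=\C$.

If $V_1=\C$, the summand of \eqref{W} vanishes for $k\ge2$, as the pentagon identity for the quantum dilogarithm predicts. If $V_1$ is the two-dimensional $\SL_2$-module, then $V_1$ is odd and its Koszul signs cancel $\sgn$. The summand is then the ordinary symmetric power $S^kV_1$, with character $[k+1]_t$.
\end{example}

\begin{example}\label{ex:dP}
Keep the same form, and let $V_1$ and $V_2$ lie in degree $0$, with weights given by alphabets $Y$ and $Y'$. For $d=(2,3)$ the variety $M_d$ is the toric surface of a hexagon. Its $H^2$ is the sum of the trivial module, the sign module of $S_2$, and the reflection module of $S_3$. Primes denote functions of $Y'$. Then
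\begin{align*}
\ch W_{2\gamma_1+3\gamma_2}&=[3]_t\,s_{11}s'_{111}+s_2\,s'_{111}+s_{11}s'_{21}\\
&=(t^2-1+t^{-2})\,e_2e_3'+e_1^2e_3'+e_2e_1'e_2'\,.
\end{align*}
At $t=1$ this is positive in the elementary symmetric functions, in agreement with \cite{BLM}. The second line shows that the Schur functions in Corollary \ref{cor:schur} cannot be replaced with elementary ones for general $t$.
\end{example}

\section{Scattering diagrams}\label{sec:diagrams}
We use the description of consistent scattering diagrams by group elements \cite{KS,Br,GHKK}, and include proofs of the properties that we need.

\subsection{Factorisations}
Let $g\in\T$ have constant term $1$, and let $\theta\in N_\R^*$. Induction on the degree shows that there is a unique factorisation
\[
g=g_+^\theta\,g_0^\theta\,g_-^\theta
\]
such that $g_+^\theta-1$, $g_0^\theta-1$ and $g_-^\theta-1$ are supported on the vectors $\beta\in N^+$ with $\theta(\beta)>0$, $\theta(\beta)=0$ and $\theta(\beta)<0$, respectively. The \emph{scattering diagram} of $g$ is the function $\theta\mapsto g_0^\theta$.

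When $\theta$ crosses a wall from its positive to its negative side, $g_-^\theta$ is multiplied on the left by the value of $g_0$ on that wall. Path-ordered products therefore depend only on the end points of the path, which is what consistency means. Up to equivalence, every consistent diagram arises from a unique $g$ \cite{KS,Br}.

For $\gamma\in N^+$, let $N_\gamma=\{\beta\in N^+:\beta\le\gamma\}$. Let $I_\gamma\subset\T$ be the two-sided ideal of sums supported on the vectors $\beta\not\le\gamma$. The factorisation above exists and is unique modulo $I_\gamma$ as well.

We call $\theta\in\gamma^\perp$ \emph{$\gamma$-generic} if it vanishes only on those elements of $N_\gamma$ which are proportional to $\gamma$. This is the meaning of `generic' in Theorem \ref{thm:main}. For such $\theta$, Lemma \ref{lem:unique} gives a unique expression
\[
g_0^\theta\equiv\prod_{\beta\in N_\gamma\cap\R\gamma}\E(\Omega_\beta(\theta);z^\beta)\pmod{I_\gamma}\,.
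\]
This defines the exponent $\Omega_\gamma(\theta)\in R((t))$. It depends only on the signs of $\theta$ on the finite set $N_\gamma$.

With $\gamma$ fixed, we say that $\theta'$ is \emph{near} $\theta$ if it has the same sign as $\theta$ on every element of $N_\gamma$ on which $\theta$ does not vanish.

\begin{lemma}\label{lem:near}
If $\theta'$ is near $\theta$, then $g_0^{\theta'}\equiv(g_0^\theta)_0^{\theta'}$ modulo $I_\gamma$.
\end{lemma}

\begin{proof}
Put $h=g_0^\theta$. Then $g=(g_+^\theta h_+^{\theta'})\,h_0^{\theta'}\,(h_-^{\theta'}g_-^\theta)$. Modulo $I_\gamma$, the three factors have the supports required for $\theta'$. Now use uniqueness.
\end{proof}

\begin{lemma}\label{lem:comm}
Suppose that $\omega$ vanishes on the span of $\Gamma=\{\beta\in N_\gamma:\theta(\beta)=0\}$, and write $g_0^\theta\equiv\prod_{\beta\in\Gamma}\E(P_\beta;z^\beta)$ modulo $I_\gamma$. Then $P_\beta=\Omega_\beta(\theta')$ for every $\beta$-generic $\theta'$ near $\theta$.
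\end{lemma}

\begin{proof}
The factors commute, so the factorisation of $g_0^\theta$ with respect to $\theta'$ is obtained by sorting them according to the sign of $\theta'$. Apply Lemma \ref{lem:near} and reduce modulo $I_\beta$.
\end{proof}

\subsection{Incoming exponents}
The linear form $\omega(\gamma,\cdot)\in\gamma^\perp$ is called the \emph{attractor point} of $\gamma$. The walls which contain it are the incoming ones.

\begin{lemma}\label{lem:attr}
The exponent $\Omega_\gamma(\theta)$ has the same value $\Omega_\gamma^*$ at all $\gamma$-generic points $\theta$ near $\omega(\gamma,\cdot)$. Every family $(\Omega_\gamma^*)_{\gamma\in N^+}$ in $R((t))$ arises from a unique $g$.
\end{lemma}

\begin{proof}
The points of $\gamma^\perp$ near $\omega(\gamma,\cdot)$ form an open convex set. It meets $\beta^\perp$, for $\beta\in N_\gamma$, only if $\omega(\gamma,\beta)=0$. Join two $\gamma$-generic points by a path in this set which crosses the hyperplanes $\gamma^\perp\cap\beta^\perp$ one at a time. At each crossing the set $\Gamma$ of Lemma \ref{lem:comm} spans a plane $\R\gamma+\R\beta$ on which $\omega$ vanishes. By that lemma, $\Omega_\gamma$ does not change at the crossing.

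For the second assertion, add $cz^\gamma$ to $g$. For $\theta\in\gamma^\perp$ this adds $cz^\gamma$ to $g_0^\theta$ modulo $I_\gamma$. By \eqref{linear}, it therefore adds $c(1-t^2)/t$ to $\Omega_\gamma^*$. It does not affect $\Omega^*_\beta$ unless $\beta\ge\gamma$. Hence the coefficients of $g$ can be chosen recursively, and in exactly one way.
\end{proof}

\subsection{Joints}
The next lemma identifies the local structure in codimension two with the problem solved in Section \ref{sec:two}.

\begin{lemma}\label{lem:joint}
Suppose that $\Gamma=\{\beta\in N_\gamma:\theta(\beta)=0\}$ spans a plane $\Pi$ on which $\omega$ is nonzero. For small $\delta>0$ and $\beta\in\Gamma$, the points $\theta_\beta^\pm=\theta\pm\delta\,\omega(\beta,\cdot)$ are $\beta$-generic, and
\[
\prod_{\beta\in\Gamma}^{\le}\E\bigl(\Omega_\beta(\theta^+_\beta);z^\beta\bigr)\equiv g_0^\theta\equiv\prod_{\beta\in\Gamma}^{\ge}\E\bigl(\Omega_\beta(\theta^-_\beta);z^\beta\bigr)\pmod{I_\gamma}\,.
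\]
In the first product $\omega(\beta,\beta')\le0$ whenever $\beta$ precedes $\beta'$, and in the second $\omega(\beta,\beta')\ge0$.
\end{lemma}

\begin{proof}
For small $\delta$ the points $\theta_\beta^\pm$ are near $\theta$. On $\Pi$ they vanish only along $\R\beta$, so they are $\beta$-generic.

By Lemma \ref{lem:unique} we can write $g_0^\theta$, modulo $I_\gamma$, as a product in the first order. Fix $\beta\in\Gamma$. The factors which precede those on the ray of $\beta$ are indexed by vectors $\beta'$ with $\omega(\beta,\beta')>0$, that is, with $\theta_\beta^+(\beta')>0$. The factors which follow the ray have $\theta_\beta^+(\beta')<0$. Thus the product of the factors on the ray is $(g_0^\theta)_0^{\theta_\beta^+}$. By Lemma \ref{lem:near}, the exponent at $\beta$ is $\Omega_\beta(\theta_\beta^+)$. The second order is treated in the same way.
\end{proof}

\section{The Lefschetz property}\label{sec:main}
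From now on we assume that every $\Omega^*_\gamma$ is a Lefschetz character.

\subsection{Walls}

\begin{proof}[Proof of Theorem \ref{thm:main}(i)]
We argue by induction on $|\gamma|$. Let $\theta$ be $\gamma$-generic, and consider the ray
\[
\theta_x=\theta+x\,\omega(\gamma,\cdot)\in\gamma^\perp\,,\qquad x\ge0\,.
\]
We may move $\theta$ slightly within $\gamma^\perp$ without changing $\Omega_\gamma(\theta)$. If $\beta,\beta'\in N_\gamma$ and $\gamma,\beta,\beta'$ are linearly independent, then
\[
(\gamma^\perp\cap\beta^\perp\cap\beta'^\perp)+\R\,\omega(\gamma,\cdot)
\]
is a proper subspace of $\gamma^\perp$. Choose $\theta$ outside these finitely many subspaces. Then for every $x$ the elements of $N_\gamma$ on which $\theta_x$ vanishes span at most a plane.

The point $\theta_x$ is $\gamma$-generic except for finitely many values $0<x_1<\dots<x_p$, and $\Omega_\gamma(\theta_x)$ is constant between these values. For large $x$ the point $\theta_x$ is near the attractor point. Hence $\Omega_\gamma(\theta_x)=\Omega_\gamma^*$ for $x>x_p$.

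Fix $j$, and put $\Omega^\pm=\Omega_\gamma(\theta_{x_j\pm\delta})$ for small $\delta>0$. We claim that if $\Omega^+$ is a Lefschetz character, then so is $\Omega^--\Omega^+$. The theorem follows from this by descending induction on $j$.

Let $\Gamma$ be the set of elements of $N_\gamma$ on which $\theta_{x_j}$ vanishes. It contains $\gamma$ and some $\beta$ which is not proportional to $\gamma$. As $\theta(\beta)\ne0$ and $\theta_{x_j}(\beta)=0$, we have $\omega(\gamma,\beta)\ne0$. So Lemma \ref{lem:joint} applies at $\theta_{x_j}$. The exponent at $\gamma$ is $\Omega^+$ in its first product and $\Omega^-$ in its second.

All exponents in the first product are Lefschetz characters. For $\beta\ne\gamma$ this is the inductive hypothesis, because $|\beta|<|\gamma|$. For $\beta=\gamma$ it is our assumption on $\Omega^+$. Apply Proposition \ref{prop:two} to this product, taking for $\gamma_1,\dots,\gamma_s$ the elements of $\Gamma$. By the uniqueness in Lemma \ref{lem:unique}, applied modulo $I_\gamma$, we get $\Omega^-=\ch W_\gamma$. By Corollary \ref{cor:two}, one summand of $W_\gamma$ has character $\Omega^+$, and all the others have Lefschetz characters. This proves the claim.
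\end{proof}

\begin{remark}\label{rem:dep}
In \cite{DMa} the initial walls are given by vectors $v_1,\dots,v_r$ in a lattice $L$ with a skew-symmetric form, together with Laurent polynomials $p_1,\dots,p_r$. The vectors need not be linearly independent. This case is covered as well.

Define $\pi:N\to L$ by $\pi(\varepsilon_i)=v_i$, and pull the form back to $N$. Take $\Omega^*_{\varepsilon_i}=p_i$ and all other incoming exponents zero. The diagram in $L_\R$ is obtained by evaluating $g_0^\theta$ at $\theta=\omega(q,\pi(\cdot))$ for $q\in L_\R$, and replacing $z^\beta$ with $z^{\pi(\beta)}$. At a general point $q$ of a wall, the linear forms $\omega(\cdot,\pi(\beta))$ with $\theta(\beta)=0$ are all multiples of one form. Hence $\omega$ vanishes on the span of these $\beta$. By Lemma \ref{lem:comm}, the exponents of the wall are sums of exponents $\Omega_\beta(\theta')$. They are therefore sums of quantum integers whenever the $p_i$ are.
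\end{remark}

\subsection{Theta functions}
Let $L\supset N$ be a lattice to which $\omega$ extends in such a way that the map
\[
L_\R\to N_\R^*\,,\qquad q\mapsto\theta_q=\omega(q,\cdot)\,,
\]
is surjective. This is the usual compatibility condition for a quantum seed. We pull the diagram back to $L_\R$ and recall the definition of its theta functions \cite{GHKK,DMa}.

Let $m\in L$, and let $q\in L_\R$ be a general point. A \emph{broken line} with ends $(m,q)$ is a piecewise straight path which comes from infinity, ends at $q$, and has finitely many bends. Its segments are labelled by monomials $c_0z^{m_0},\dots,c_lz^{m_l}$, subject to the following conditions.
\begin{itemize}
\item The first label is $z^m$, and the $j$th segment has velocity $-m_j$.
\item Each bend takes place at a general point $q'$ of a wall $\theta_{q'}(\beta)=0$ which the path crosses.
\item Put $f=g_0^{\theta_{q'}}$, and let $\epsilon$ be the sign of $-\omega(\beta,m_j)$. Then the label $c_{j+1}z^{m_{j+1}}$ after the bend is the full term with exponent $m_{j+1}$ in $f^\epsilon\,c_jz^{m_j}f^{-\epsilon}$.
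\end{itemize}
The \emph{quantum theta function} $\vartheta_{m,q}$ is the sum of the last labels of all these broken lines. For each $\gamma\in\N^r$ only finitely many broken lines have last exponent $m+\gamma$, and they depend only on $g$ modulo $I_\gamma$.

\begin{proof}[Proof of Theorem \ref{thm:main}(ii)]
At a bend, $f$ is a product of commuting factors $\E(\Omega_{k\beta};z^{k\beta})$, where $\beta$ is primitive and $k\ge1$. By part (i), their exponents are Lefschetz characters. Adding a multiple of $\beta$ to $m_j$ does not change $\omega(\beta,m_j)$. So Lemma \ref{lem:bend} applies to each factor in turn, always with the same sign $\epsilon$. It follows that $c_{j+1}$ is the product of $c_j$ and a Lefschetz character. Since $c_0=1$, the last coefficient of each broken line is a Lefschetz character. Each coefficient of $\vartheta_{m,q}$ is a finite sum of such coefficients.
\end{proof}

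\subsection{Hecke characters and cluster algebras}
We finish by deducing the two corollaries stated in the introduction.

\begin{proof}[Proof of Corollary \ref{cor:schur}]
Let $Y_i$ have $n_i$ letters, and take $H=\GL_{n_1}\times\dots\times\GL_{n_r}$. Then $\Omega^*_{\varepsilon_i}$ is the character of the vector representation of the $i$th factor, so Theorem \ref{thm:main} applies.

The recursive construction of $g$, and of its factorisations, shows that all exponents are polynomials in the letters. It also shows that they are compatible with setting a letter equal to zero. Rescaling $Y_i$ has the same effect as rescaling $z^{\varepsilon_i}$, so $\Omega_\gamma(\theta)$ is homogeneous of degree $m_i$ in $Y_i$. Thus $\Omega_\gamma(\theta)$ is a well-defined symmetric function in each alphabet.

Choose $n_i\ge m_i$. The products $s_{\lambda^1}[Y_1]\cdots s_{\lambda^r}[Y_r]$ with $\lambda^i\vdash m_i$ are then distinct irreducible characters of $H$. Their multiplicities in a Lefschetz character are sums of quantum integers. The quantum characteristic map identifies these products with the irreducible characters of $\cH_{m_1}(\tau)\otimes\dots\otimes\cH_{m_r}(\tau)$. The same argument applies to the coefficient of $z^{m+\gamma}$ in $\vartheta_{m,q}$.
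\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:cluster}]
Take $H$ trivial, $\Omega^*_{\varepsilon_i}=1$ for all $i$, and all other incoming exponents zero. This is the quantum cluster scattering diagram. By \cite{DMa}, each quantum cluster corresponds to a chamber of this diagram. Up to a linear relabelling of the exponents, the expansion of a theta function in that cluster is $\vartheta_{m,q}$ for a general point $q$ of the chamber. Now apply Theorem \ref{thm:main}(ii).
\end{proof}

\begin{remark}
Mandel and Qin \cite{MQ} proved that the quantum bracelets basis in the Kauffman skein algebra of an unpunctured marked surface coincides with the quantum theta basis. By Corollary \ref{cor:cluster}, the expansion of a bracelet with respect to any triangulation therefore has coefficients which are sums of quantum integers.
\end{remark}

\end{document}
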